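\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Int}{\operatorname{Int}}

\title{Symplectic caps for weak fillings in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every weak symplectic filling, of any dimension, is a domain in a closed symplectic manifold. This answers a question of Conway and Etnyre and extends a four-dimensional theorem of Eliashberg and Etnyre. The closed manifold can be chosen to retract onto the filling, and to be symplectically aspherical if the filling is. We also show that no condition on the boundary is needed after multiplication by a small disc. The caps are Donaldson hypersurfaces with prescribed boundary in a symplectic manifold provided by the Eliashberg--Murphy $h$-principle.
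\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\ge2$, manifolds are oriented, and contact structures are positive and co-oriented. Let $(V,\xi=\ker\alpha)$ be a closed contact manifold of dimension $2n-1$, possibly disconnected. Following \cite{MNW}, a closed $2$-form $\omega$ on $V$ \emph{weakly dominates} $\xi$ if
\[
\alpha\wedge(\omega+\tau\,d\alpha)^{n-1}>0\qquad\text{for all }\tau\ge0 .
\]
This does not depend on the choice of $\alpha$, and for $n=2$ it says that $\omega|_\xi>0$. A compact symplectic manifold is a \emph{weak filling} if its form weakly dominates a contact structure on its boundary.

A \emph{cap} of $(V,\omega)$ is a compact connected symplectic manifold $(C,\Omega)$ with $\p C=-V$ and $\Omega|_V=\omega$. A \emph{formal cap} of $V$ is a compact connected manifold $N$ with $\p N=-V$, together with a stable complex structure which agrees on a collar with that of the symplectization of $V$. A map is \emph{$n$-connected} if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.

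We fix an arbitrary closed connected symplectic manifold $(P,\sigma)$ of dimension $2n+2$ which carries a Hermitian line bundle $L$ of curvature $-i\sigma$. The projective space and the torus are the main examples. Our main result is the following.

\begin{theorem}\label{thm:cap}
Let $\omega$ weakly dominate $\xi$, and let $N$ be a formal cap of $V$ over which $\omega$ extends as a closed form $\omega_N$. Then for every sufficiently large integer $k$ there are a cap $(C,\Omega)$ of $(V,\omega)$ and an $n$-connected map $q\colon C\to N\vee P$ equal to the identity on $V$. The components $r\colon C\to N$ and $p\colon C\to P$ of $q$ satisfy, for some $K>0$,
\[
[\Omega]=r^*[\omega_N]+Kp^*[\sigma],\qquad
c_1(C)=r^*c_1(N)+p^*\bigl(c_1(P)-kc_1(L)\bigr).
\]
The smooth manifold $C$ and the map $q$ do not depend on $\omega$ or $\omega_N$.
\end{theorem}

\begin{remark}
A suitable $N$ always exists; see the proof of Corollary~\ref{cor}. Conversely, every cap is a formal cap over which $\omega$ extends. So a map from $V$ to any space extends over some cap of $(V,\omega)$ if and only if it extends over some such formal cap. The only obstruction lies in complex bordism.
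\end{remark}

Taking for $N$ the mirror image of a filling, we obtain:

\begin{theorem}\label{thm:embed}
Every connected weak filling $(W,\omega)$ of dimension $2n$ is a domain in a closed symplectic manifold $(X,\Omega)$ which admits a retraction $r\colon X\to W$. Moreover, one can arrange that for a map $p\colon X\to P$, constant on $W$, and some $K,k>0$,
\[
[\Omega]=r^*[\omega]+Kp^*[\sigma],\qquad
c_1(X)=r^*c_1(W)+p^*\bigl(c_1(P)-kc_1(L)\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] For every $(V,\xi)$ there is a simply connected manifold $C$ which carries a cap of $(V,\omega)$ for each $\omega$ weakly dominating $\xi$. In particular, any boundary component of a weak filling is itself weakly fillable.
\item[(b)] If $[\omega]$ vanishes on $\pi_2(W)$, then $X$ in Theorem~\ref{thm:embed} can be chosen so that $[\Omega]$ vanishes on $\pi_2(X)$. The same choice does this for $c_1$. In particular, every connected Liouville domain is a domain in, and a retract of, a closed symplectically aspherical manifold.
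\end{itemize}
\end{corollary}

Some condition on $\p W$ is necessary in Theorem~\ref{thm:embed}; see Section~\ref{sec:known}. After one stabilization, however, none is needed.

\begin{theorem}\label{thm:stable}
Let $(W,\omega)$ be any compact symplectic manifold of dimension $2n$, with arbitrary boundary. For small $\e>0$ the product of $W$ with the standard disc $D^2(\e)$ embeds as a domain in a closed symplectic manifold.
\end{theorem}

\begin{remark}
Weak fillings of dimension four were embedded in closed symplectic manifolds by Eliashberg \cite{El}, whose caps have $H_1=0$, and by Etnyre \cite{Et}. In higher dimensions \emph{strong} fillings were embedded by Conway--Etnyre \cite{CE} and Lazarev \cite{La}. The weak case is Question~1.10 of \cite{CE}, and is recorded as open in \cite{AEO}. As far as we know, the retraction and the asphericity statements are new even for strong fillings of dimension four.
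\end{remark}

\section{Proof of Theorem \ref{thm:cap}}

We shall realize $V$ as a contact submanifold of the concave boundary of a symplectic manifold $M$ of dimension $2n+2$. That boundary may be taken overtwisted whatever $\xi$ is, so $M$ can be built by $h$-principles. The cap will be a hypersurface in $M$ bounded by $V$. We begin with the construction of this hypersurface.

\subsection*{Hyperplane sections with prescribed boundary}

\begin{proposition}\label{prop:hat}
Let $(M,\Omega_M)$ be a compact connected symplectic manifold of dimension $2n+2$, and $\Lambda\to M$ a Hermitian line bundle with a unitary connection of curvature $-i\Omega_M$. Assume the following.
\begin{itemize}
\item[(a)] The boundary $Y$ of $M$ has a collar $[1,5]\times Y$, with $Y=\{u=1\}$, over which $\Lambda$ is trivial and $\nabla=d-iu\beta$. Here $u$ is the collar coordinate and $\beta$ is a contact form on $Y$.
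\item[(b)] $V\subset Y$ is the zero set of a smooth function $f\colon Y\to\C$. It has a neighborhood $U=V\times\{|z|<\delta\}$ on which $f=z=x+iy$ and $\beta=\alpha+x\,dy-y\,dx$.
\end{itemize}
Then for all large $k$ the bundle $\Lambda^k$ has a section $s$, transverse to zero and equal to a positive multiple of $f$ near $Y$, whose zero set $Z$ is symplectic. The inclusion $Z\to M$ is $n$-connected.
\end{proposition}

Put $\zeta=\ker\beta$, and let $R$ be the Reeb field of $\beta$. Choose an almost complex structure $J$ compatible with $\Omega_M$ which, on the collar, satisfies $J(u\p_u)=R$ and restricts to a $u$-independent complex structure on $\zeta$. On $U$ the field $R$ is the Reeb field of $\alpha$, and $\zeta$ is the $d\beta$-orthogonal sum of $\xi$ and the span of $\p_x+yR$ and $\p_y-xR$. After shrinking $\delta$ we may require that on $U$
\[
J\xi=\xi,\qquad J(\p_x+yR)=\p_y-xR .
\]
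Then $f$, regarded as a $u$-independent function, is $J$-holomorphic on $[1,5]\times U$.

All norms and distances below refer to the metric $k\Omega_M(\cdot,J\cdot)$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$ and are uniform on $M$. We write $\nabla s=\p s+\db s$ for the splitting into complex linear and antilinear parts. A section $b$ of $\Lambda^k$ is \emph{$\kappa$-bounded} if
\[
|b|,\ |\nabla b|,\ |\nabla^2b|\le\kappa,\qquad |\db b|,\ |\nabla\db b|\le\kappa k^{-1/2}.
\]
We use the following relative form of the transversality theorem of Donaldson and Auroux.

\begin{theorem}[Mohsen \cite{Mo}, Section 1]\label{thm:mohsen}
Let $S$ be a compact submanifold of an almost K\"ahler manifold with a prequantum bundle $\Lambda$, and let $\kappa,\e>0$. There is $\eta>0$ with the following property for all large $k$. To any $\kappa$-bounded section of $\Lambda^k$ one can add an $\e$-bounded section so that the sum $b$ satisfies, at each point of $S$, either $|b|\ge\eta$, or $|\ell\circ\nabla b|_{TS}|\ge\eta$ for every unit real covector $\ell$ on the fiber.
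\end{theorem}

Apply this three times, starting from the zero section, with $S=M$, $\{3\}\times Y$ and $\{3\}\times V$. Take each perturbation small enough to preserve half of the estimates already obtained. (To avoid submanifolds with boundary, extend the collar slightly to get an open manifold $\widehat M$ and work in $\widehat M\times\C$. Replace $M$ by a closed hypersurface of $\widehat M\times\R$ containing $M\times\{0\}$, and restrict the resulting section to $M\times\{0\}$.)

The fields $\zeta$ and $\xi$ are hyperplanes in $TY$ and $TV$. If we choose $\ell$ to annihilate the derivative in the direction normal to the hyperplane, we get a lower bound for the derivative along the hyperplane. Finally, multiply the section by a fixed function of $u$ which vanishes near $u=1$ and equals $1$ for $u\ge2$. We obtain $\kappa,\eta>0$ and, for all large $k$, a $\kappa$-bounded section $b$ which vanishes near $Y$ and satisfies
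\begin{align}
\max(|b|,|\nabla b|)&\ge\eta\quad\text{outside }[1,2]\times Y,\label{T1}\\
\max(|b|,|\nabla b|_\zeta|)&\ge\eta\quad\text{on }\{3\}\times Y,\label{T2}\\
\max(|b|,|\nabla b|_\xi|)&\ge\eta\quad\text{on }\{3\}\times V.\label{T3}
\end{align}

Next, regard the function $A=e^{k(3-u)}$ as a section of $\Lambda^k$ over the collar. We have $\nabla A=-k(du+iu\beta)A$. Hence $A$ is holomorphic, and its covariant derivative vanishes on $\zeta$. Let $\chi(u)$ be a fixed cut-off function equal to $1$ for $u\le4$ and to $0$ near $u=5$, and set
\[
a=\chi Af,\qquad s=a+b .
\]
On the whole collar $|\nabla a|=O(k^{1/2}A)$. For $u\ge4$ the quantities $a$, $\nabla a$ and $\nabla\db a$ are $O(ke^{-k})$. Since $\db f=0$ on $[1,5]\times U$ and $|f|$ is bounded below elsewhere, we have $|\db f|=O(k^{-1/2}|f|)$ and $|\nabla\db f|=O(k^{-1}|f|)$. Also $\nabla_{\p_u}a=-ka$ for $u\le4$, and $|\p_u|=\sqrt{k/u}$. Thus for $u\le4$
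\begin{equation}\label{eq:a}
|\db a|=O(k^{-1/2}|a|),\quad |\nabla\db a|=O(|a|),\quad
|\nabla a|\ge k^{1/2}|a|,\quad \nabla a|_\zeta=A\,df|_\zeta .
\end{equation}

\begin{lemma}\label{lm:key}
For large $k$, at every point $m\in M$ where $|\p s|\le|\db s|$ we have
\[
|s|\ge\eta/2,\qquad |\nabla s|+|\nabla\db s|=O(k^{-1/2}).
\]
\end{lemma}

\begin{proof}
We first show that at $m$
\begin{equation}\label{eq:small}
|a|+|\nabla s|+|\nabla\db s|=O(k^{-1/2}).
\end{equation}
By assumption $|\nabla s|\le2|\db s|$. So \eqref{eq:small} is clear if $m$ is outside the collar or $u\ge4$. If $u\le4$, then \eqref{eq:a} gives
\[
k^{1/2}|a|-\kappa\le|\nabla s|\le2|\db s|=O\bigl(k^{-1/2}(1+|a|)\bigr).
\]
Hence $|a|=O(k^{-1/2})$, and the other two bounds follow from this inequality and \eqref{eq:a}.

It remains to prove that $|b(m)|\ge\eta-o(1)$. There are three cases.

\emph{Case 1: $m$ is outside the collar, or $A\le k^{-1}$.} Then $|\nabla a|=O(k^{-1/2})$. So $|\nabla b|=o(1)$ by \eqref{eq:small}, and \eqref{T1} gives $|b|\ge\eta$.

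\emph{Case 2: $k^{-1}\le A\le k^{1/4}$.} Then $|u-3|\le(\log k)/k$, so $m$ is at distance $o(1)$ from a point $m'\in\{3\}\times Y$. By \eqref{eq:a}, $|\nabla a|_\zeta|=O(k^{-1/4})$. Therefore $|\nabla b|_\zeta|=o(1)$ at $m$. Since $|\nabla^2b|\le\kappa$ and $\zeta$ is a fixed smooth distribution, the same holds at $m'$. Now \eqref{T2} gives $|b(m')|\ge\eta$, whence $|b(m)|\ge\eta-o(1)$.

\emph{Case 3: $A\ge k^{1/4}$.} Then $|f|=|a|/A=O(k^{-3/4})$, so $m$ lies in $[1,3]\times U$ and $|z|=O(k^{-3/4})$. There $|dz|_\zeta|$ is bounded below by a constant times $k^{-1/2}$, while
\[
A\,|dz|_\zeta|=|\nabla a|_\zeta|\le|\nabla s|+|\nabla b|=O(1).
\]
So $A=O(k^{1/2})$, and again $|u-3|\le(\log k)/k$. Consequently $m$ is at distance $o(1)$ from a point $m'\in\{3\}\times V$. Since $dz$ vanishes on $\xi$, we have $\nabla a|_\xi=0$, and so $|\nabla b|_\xi|=o(1)$ at $m$. We conclude as in Case 2, using \eqref{T3}.
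\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hat}]
Near $Y$ we have $s=Af$. By Lemma~\ref{lm:key}, $|\db s|<|\p s|$ at every zero of $s$. Hence $s$ is transverse to zero and $Z$ is symplectic \cite[Proposition 3]{Do}.

For the last assertion we adapt Donaldson's Morse-theoretic argument. On $M\setminus Z$ put $h=\log|s|$, $\theta=\nabla s/s$ and $\gamma=\db s/s$. Then $dh=\operatorname{Re}\theta$, $d\theta=-ik\Omega_M$ and $\theta\circ J=i\theta-2i\gamma$. It follows that
\[
d(dh\circ J)=k\Omega_M+2\operatorname{Im}d\gamma .
\]
At a critical point of $h$ we have $\operatorname{Re}\theta=0$, so $|\p s|=|\db s|$. Lemma~\ref{lm:key} then gives $|d\gamma|=O(k^{-1/2})$. For large $k$ the Hessian $H$ of $h$ at such a point therefore satisfies
\[
H(v,v)+H(Jv,Jv)=-d(dh\circ J)(v,Jv)<0\qquad(v\ne0).
\]
A subspace on which $H\ge0$ contains no complex line, so its dimension is at most $n+1$. Thus $H$ has at least $n+1$ negative eigenvalues.

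The critical points lie in $\{|s|\ge\eta/2\}$, and $\p_uh=-k$ near $Y$. So they form a compact subset of $\Int M\setminus Z$. After a small perturbation near this set, $h$ is a Morse function all of whose indices are at least $n+1$. The descending gradient field of $e^{2h}$ vanishes on $Z$ and points into $M$ along $Y\setminus V$. The points which it carries to critical points of $h$ form a finite union of submanifolds of codimension at least $n+1$. A generic map $(D^i,\p D^i)\to(M,Z)$ with $i\le n$ avoids them. It is therefore carried by the flow into $\{|s|\le\e\}$, which for small $\e$ is a tubular neighborhood of $Z$.
\end{proof}

\subsection*{The ambient manifold}

We need two $h$-principles.

\begin{theorem}[Borman--Eliashberg--Murphy \cite{BEM}]\label{thm:BEM}
An almost contact structure on a closed connected manifold of dimension at least $3$, which is contact near a proper closed subset, is homotopic relative to that subset to an overtwisted contact structure.
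\end{theorem}

\begin{theorem}[Eliashberg--Murphy \cite{EM}, Theorem 1.1]\label{thm:EM}
Consider a connected almost symplectic cobordism of dimension at least $4$ between non-empty contact manifolds. Suppose that the negative end is overtwisted and, in dimension $4$, that the positive end is overtwisted too. Then the almost symplectic structure is homotopic, relative to the boundary, to the differential of a Liouville form which makes it a Liouville cobordism between the given contact structures.
\end{theorem}

Let $N$ be a formal cap of $V$. Round the corners of $N\times D^2$ and form the interior connected sum
\[
M=(N\times D^2)\,\#\,P .
\]
Its boundary $Y$ is connected and contains $V=\p N\times\{0\}$ as the zero set of the projection $f\colon Y\to D^2\subset\C$.

\begin{lemma}\label{lm:ambient}
After $\alpha$ and $f$ are multiplied by positive constants, $M$ carries a symplectic form $\Omega_M$ and a bundle $\Lambda$ satisfying the hypotheses of Proposition~\ref{prop:hat}. There is a $(2n+1)$-connected map $M\to N\vee P$ with smooth components $r$ and $p$ such that:
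\begin{itemize}
\item[(i)] near $Y$ the map $p$ is constant and $r$ is independent of $u$, and $r|_V$ is the identity;
\item[(ii)] $\Lambda\cong p^*L$, and $\Omega_M=p^*\sigma+d\mu$ with $\mu=u\beta$ near $Y$;
\item[(iii)] $TM$ is stably isomorphic to $r^*TN\oplus p^*TP$ as a complex bundle, by an isomorphism which is the obvious one along $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B\subset P$ be a Darboux ball and $\lambda_0$ the radial primitive of $\sigma$ near $B$. Write $M=M_1\cup(P\setminus\Int B)$, where $M_1$ is $N\times D^2$ with an open ball removed. Collapsing the neck of the connected sum and projecting $N\times D^2$ to $N$ gives a map $M\to N\vee P$. Up to homotopy it is the attachment of a $(2n+2)$-cell, so it is $(2n+1)$-connected. We choose its components smooth, with $p$ equal to the identity near $P\setminus\Int B$ and $p(M_1)\subset B$.

The stable complex structures of the two summands define one on $M$, with underlying bundle $r^*TN\oplus p^*TP$. Let $Q$ be the union of $P\setminus\Int B$ and a small closed neighborhood of $V$. On $Q$ the stable structure is represented by an almost complex structure. On the first part we take one compatible with $\sigma$. On the second we take one compatible with the symplectization of $\alpha+x\,dy-y\,dx$, which along $V$ is the product structure on $TN\oplus\C$.

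The set $M\setminus Q$ is connected and meets $\p M$. So, up to homotopy, $M$ is obtained from $Q$ by attaching cells of dimension at most $2n+1$. The map $SO(2n+2)/U(n+1)\to SO/U$ is $(2n+1)$-connected. Hence our almost complex structure extends from $Q$ to $M$ within the given stable class.

The induced almost contact structure on $Y$ is contact near $V$. By Theorem~\ref{thm:BEM} we can deform it, relative to a neighborhood of $V$, to an overtwisted contact structure $\zeta$. Choose a contact form $\beta_0$ for $\zeta$ equal to $\alpha+x\,dy-y\,dx$ near $V$. Now $M_1$ is an almost symplectic cobordism of dimension at least $6$ from $(Y,\zeta)$ to the standard contact sphere $\p B$. Theorem~\ref{thm:EM} gives it a Liouville form $\lambda$.

Multiply $\lambda$ by a small constant and attach pieces of the symplectizations at both ends. In this way we arrange that $\lambda=\lambda_0$ near $\p B$, and that $\lambda=u\beta$ on a collar $[1,5]\times Y$, where $\beta=c\beta_0$ for a small constant $c>0$. Replacing $\alpha$ by $c\alpha$ and $f$ by $\sqrt c\,f$ gives hypothesis (b).

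Define $\Omega_M$ as $d\lambda$ on $M_1$ and as $\sigma$ on $P\setminus\Int B$. Trivialize $L$ near $B$ so that its connection is $d-i\lambda_0$. Let $\Lambda$ be $L$ over $P\setminus\Int B$, and the trivial bundle with connection $d-i\lambda$ over $M_1$. A homotopy of $r$ and $p$ supported near $Y$ gives (i). For (ii) take $\mu=\lambda-p^*\lambda_0$ on $M_1$, extended by zero. Property (iii) holds because all deformations of the almost complex structure were fixed along $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cap}]
Apply Proposition~\ref{prop:hat} to the manifold of Lemma~\ref{lm:ambient}. The hypersurface $Z$ is connected. Near its boundary it coincides with $[1,5]\times V$, and its symplectic form $\Omega_Z$ is $d(u\alpha)$ there. The composition $Z\to M\to N\vee P$ is $n$-connected and is the identity on $V$. Nothing so far depends on $\omega$.

For large $K$ the forms $K\Omega_Z+\tau r^*\omega_N$, $\tau\in[0,1]$, are symplectic on $Z$. Near $V$ the one with $\tau=1$ equals $\omega+d(t\alpha)$, where $t=Ku$. The same expression defines a symplectic form on $[0,K]\times V$, because
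\[
\bigl(\omega+d(t\alpha)\bigr)^n=n\,dt\wedge\alpha\wedge(\omega+t\,d\alpha)^{n-1}>0
\]
by weak domination. The union $C=([0,K]\times V)\cup Z$ thus carries a symplectic form $\Omega$ which restricts to $\omega$ on $\{0\}\times V$. This is the required cap.

Extend $r$ and $p$ over the added collar independently of $t$. Then
\begin{equation}\label{eq:class}
\Omega=r^*\omega_N+Kp^*\sigma+d\nu,\qquad \nu|_{\p C}=0,
\end{equation}
where $\nu=K\mu$ on $Z$ and $\nu=t\alpha$ on the collar. The normal bundle of $Z$ in $M$ is $\Lambda^k$. So Lemma~\ref{lm:ambient} gives a stable complex isomorphism
\begin{equation}\label{eq:bundle}
TC\oplus p^*L^k\cong r^*TN\oplus p^*TP,
\end{equation}
which is the obvious one along $\p C$. The two formulas of the theorem follow from \eqref{eq:class} and \eqref{eq:bundle}.
\end{proof}

\section{Embeddings into closed symplectic manifolds}

The germ of a symplectic form along a co-oriented hypersurface is determined by its restriction to the hypersurface. A weak filling can therefore be glued to any cap of its boundary.

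\begin{proof}[Proof of Theorem \ref{thm:embed}]
Let $V=\p W$. The double $\p(W\times[0,1])$ has a stable complex structure whose underlying bundle is the pull-back of $TW$ under the projection $\pi$ to $W$. It restricts to the given structure on the face $W\times\{1\}$. Let $N$ be the closure of the complement of this face.

The forms $\tau\omega+d(t\alpha)$ on $\{t\geq 0\}\times V$ are non-degenerate for $\tau\ge0$ and $(t,\tau)\ne(0,0)$. Hence along $V$ the complex structure defined by $\omega$ is canonically homotopic to that of the symplectization. So $N$ is a formal cap, and we may take $\omega_N=\pi^*\omega$.

Let $C$ be the cap given by Theorem~\ref{thm:cap}, and put $X=W\cup_VC$. The identity of $W$ and the composition $C\to N\to W$ define a retraction $r\colon X\to W$. Extend $p$ over $W$ as a constant map. Since $\nu$ vanishes on $V$, integrating \eqref{eq:class} over the part of a $2$-cycle lying in $C$ gives the formula for $[\Omega]$. The isomorphism \eqref{eq:bundle} extends over $W$ by the identity, which gives the formula for $c_1(X)$.
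\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Choose a map $V\to(\C P^\infty)^j$ which is surjective on $H^2(\,\cdot\,;\R)$. The complex bordism groups of a point vanish in odd degrees \cite{Mi}, and the target has only even-dimensional cells. So its complex bordism groups vanish in odd degrees too. Thus $-V$ bounds a stably complex manifold $N$ over which the map extends.

Interior surgeries on $0$- and $1$-spheres, framed compatibly with the stable complex structure, make $N$ connected and simply connected. The map extends over these surgeries because its target is simply connected. Every closed $2$-form on $V$ now extends over $N$. Apply Theorem~\ref{thm:cap} with $P=\C P^{n+1}$. Since $n\ge2$, we get $\pi_1(C)=\pi_1(N\vee P)=1$. For the last assertion, cap off all the other boundary components.

(b) Take $P=T^{2n+2}$. Classes pulled back from $P$ vanish on $\pi_2(X)$, and $r$ takes spheres in $X$ to spheres in $W$.
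\end{proof}

The proof of Theorem~\ref{thm:stable} uses two more $h$-principles.

\begin{theorem}[Casals--Pancholi--Presas \cite{CPP}, Theorem 2]\label{thm:CPP}
A formal isocontact embedding of codimension two into a contact manifold of dimension at least $5$ can be deformed to an isocontact embedding.
\end{theorem}

\begin{theorem}[Gromov \cite{Gr}; see \cite{EMi}, Theorem 12.1.1]\label{thm:Gromov}
Let $\iota\colon(O,\omega)\to(W',\Omega)$ be an embedding of codimension at least two between symplectic manifolds, with $O$ open and $\iota^*[\Omega]=[\omega]$. Suppose that $d\iota$ is homotopic, through injective homomorphisms covering $\iota$, to an isosymplectic homomorphism. Then $\iota$ is isotopic to an isosymplectic embedding.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
We may assume that $W$ is connected. If it is closed, use $W\times S^2$. Otherwise extend $\omega$ over an exterior collar of $\p W$ and remove an open Darboux ball from the interior of this collar. The result is an almost symplectic cobordism $E\supset W$ whose negative end $S$ is a sphere with the standard almost contact structure. Apply Theorem~\ref{thm:BEM} to both ends, and then Theorem~\ref{thm:EM}. We get a Liouville form $\lambda$ on $E$ such that $d\lambda$ is homotopic to $\omega$ through non-degenerate forms.

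The contact form $\alpha=\lambda|_S$ defines an overtwisted structure in the standard almost contact class. So the equatorial embedding of $S$ in the standard contact sphere $S^{2n+1}$ is formally isocontact. By Theorem~\ref{thm:CPP} there is a genuine isocontact embedding, and its normal bundle is trivial because $H^2(S;\mathbb Z)=0$. By the contact neighborhood theorem there are $\delta>0$, a star-shaped domain $B\subset\C^{n+1}$ and an embedding
\[
S\times D^2(\delta)\to\p B
\]
which pulls back the radial Liouville form to $\alpha+x\,dy-y\,dx$.

Along this embedding attach to $B$ the manifold $E\times D^2(\delta)$, with the Liouville form $\lambda+x\,dy-y\,dx$, by matching the Liouville flows. The Liouville field points outward along every remaining boundary face. Rounding the corners, we obtain a Liouville domain $(W',\lambda')$.

Since $\omega$ is exact near $S$, there is a closed form $\omega'$ on $E$ which vanishes near $S$ and equals $\omega$ on an open connected neighborhood $O\subset\Int E$ of $W$. Pull it back to $E\times D^2(\delta)$ and extend it by zero over $W'$. For large $K$ the form $\Omega=Kd\lambda'+\omega'$ makes $W'$ a weak filling.

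The restriction of $\Omega$ to $O\times\{0\}$ is $Kd\lambda+\omega$. This form is cohomologous to $\omega$ and, for large $K$, homotopic to it through non-degenerate forms. Theorem~\ref{thm:Gromov} therefore gives an isosymplectic embedding of $(O,\omega)$ in $\Int W'$. It is isotopic to the inclusion, so its normal bundle is trivial. By the symplectic neighborhood theorem $W\times D^2(\e)$ embeds in $W'$ for small $\e$. Now apply Theorem~\ref{thm:embed} to $W'$.
\end{proof}

\section{Boundary conditions and earlier work}\label{sec:known}

We close by reviewing which conditions on $\p W$ are now known to guarantee that $W$ is a domain in a closed symplectic manifold.

\medskip\noindent\emph{Strong convexity suffices.} This was proved for Stein domains by Lisca--Mati\'c \cite{LM}, in dimension four by Etnyre--Honda \cite{EH}, and in general in \cite{CE,La}. Caps of overtwisted manifolds were constructed in \cite{EM}. The proofs in \cite{CE,La} pass through a Weinstein cobordism to a Stein fillable manifold and then use \cite{LM}. Ours uses neither step.

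\medskip\noindent\emph{Weak convexity suffices.} This is \cite{El,Et} in dimension four, and Theorem~\ref{thm:embed} in general.

\medskip\noindent\emph{Non-degeneracy of $\omega$ on a positive contact structure does not suffice.} Let $(V,\ker\alpha)$ be a connected overtwisted $5$-manifold, and let $W$ be the hypersurface $Z$ constructed for it above, with its concave boundary. The contact form $-\alpha$ is positive on $\p W=-V$, and the symplectic form is non-degenerate on its kernel. If $W$ were a domain in a closed symplectic $6$-manifold, the complement would be a strong filling of $V$. This is impossible by \cite{Ni,BEM}, since symplectic $6$-manifolds are semi-positive. The example also shows that the disc in Theorem~\ref{thm:stable} cannot be omitted.

\medskip\noindent\emph{We do not know whether degenerate pseudoconvexity suffices.} The basic case is a boundary which is a symplectic mapping torus. In dimension three these have caps by \cite[Theorem 3.1]{El}. The higher-dimensional problem is raised in \cite[Question 5.1]{AEO}, and we have not solved it. The holomorphic section $A$ in Proposition~\ref{prop:hat} uses the contact form in an essential way. For such boundaries we obtain only Theorem~\ref{thm:stable}.

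\begin{remark}
The sources of our method are as follows. Approximately holomorphic sections are due to Donaldson \cite{Do} and Auroux \cite{Au}. Their contact and relative versions are due to Ibort--Mart\'inez-Torres--Presas \cite{IMP} and Mohsen \cite{Mo}. Presas \cite{Pr} constructed Donaldson submanifolds of manifolds with contact boundary, but there the boundary of the submanifold is an output of the construction. The point of Proposition~\ref{prop:hat} is that it can be prescribed. Symplectic surfaces with prescribed transverse boundary in four-dimensional caps are the \emph{hats} of Etnyre--Golla \cite{EG}. Closing a Liouville cobordism by a connected sum with a closed symplectic manifold, and concatenating sutured cobordisms as in the proof of Theorem~\ref{thm:stable}, are operations from \cite{EM}. The absorption of a closed form by a large multiple of a symplectic form goes back to \cite{El,Et,MNW}.
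\end{remark}

\begin{remark}
Fine and Panov \cite{FP} used Donaldson submanifolds of twistor spaces to map a closed symplectic manifold with positive degree onto any closed even-dimensional manifold. If the target is connected and stably complex, Theorem~\ref{thm:cap} gives degree one. Indeed, the complement of a ball in the target is a formal cap of the standard contact sphere. Glue a symplectic ball to the resulting cap and extend $r$ over it by the identity.
\end{remark}

\end{document}
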